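\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\tr}{\operatorname{tr}}

\title{The scaling limit of the subcritical loop-soup field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

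\begin{abstract}
We prove that the signed occupation field of the planar random-walk loop soup has a scaling limit at every intensity $0<\theta\le\frac12$, as conjectured by Jego, Lupu and Qian. Give the clusters independent signs $\sigma$, and let $\ell$ be the occupation field. Then $\sigma\ell^{1-\theta}$ converges, without renormalization, to an explicit multiple of the signed sum of the Minkowski contents of the Brownian loop soup clusters. The signs alone have the same limit after multiplication by $|\log\delta|^{1-\theta}$, where $\delta$ is the mesh. We also show that the Minkowski gauge is exactly $r^2|\log r|^{1-\theta}$, and we find the sharp asymptotics of the one-arm probability, with the same constant on the lattice and in the continuum. For $\theta<\frac12$, the gauge and the continuum one-arm probability were known up to a factor $|\log r|^{o(1)}$.

The proof adapts the Green function test that Cai introduced for Brownian loop-catchers. We test a cluster against small random probes. One probe identifies the scaling limit of the cluster. Two probes in a common loop soup show that the resulting identity holds for spatial averages in each realization, with errors that are summable over scales. This carries the mass of a cluster from the macroscopic scale down to a single vertex.
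\end{abstract}

\section{Introduction}

At intensity $\theta=\frac12$, the loop soup is a geometric form of the Gaussian free field (GFF). Its occupation field $\ell$ is half the square of the GFF~\cite{LJ11}. On the cable system, the GFF itself is recovered by giving each cluster of loops an independent sign $\sigma$~\cite{Lup16}. Thus $\sigma\ell^{1/2}$ has a scaling limit. In the plane, this limit is the signed sum of the Minkowski contents of the clusters of the Brownian loop soup~\cite{ALS20a,ALS23}.

The planar Brownian loop soup has nontrivial clusters for all $\theta\in(0,\frac12]$, corresponding to central charge $c=2\theta$~\cite{LW04,SW12}. For $\theta<\frac12$ there is no Gaussian description. Jego, Lupu and Qian~\cite{JLQa,JLQb} nevertheless constructed a conformally invariant field $h_\theta$ from these clusters. They proved that a macroscopic cluster hits a ball of radius $r$ with probability $|\log r|^{\theta-1+o(1)}$, that the clusters have Minkowski contents in the corresponding non-explicit gauge, and that $h_\theta$ is the signed sum of these contents. They conjectured that $h_\theta$ is the scaling limit of the lattice field $\sigma\ell^{1-\theta}$.

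In this paper we prove this conjecture and remove the $o(1)$ from the gauge. The main difficulty is that a cluster occupies a vanishing fraction of the lattice, and its mass is built up over all $\log(1/\delta)$ scales. Convergence of the clusters as sets therefore does not control their masses. We need an estimate whose errors can be summed over scales, and we obtain it from the testing method of Cai~\cite{Cai26}.

We first state the convergence of the field, then the one-point density, and then the convergence of clusters on which both rely.

\subsection{The lattice field and its limit}

Let $D\subset\C$ be a bounded simply connected domain and let $0<\theta\le\frac12$. Let $\cL$ be the Brownian loop soup in $D$, whose intensity is $\theta$ times the loop measure. Two loops belong to the same \emph{cluster} if a finite chain of intersecting loops joins them. We identify a cluster with the union of its loops.

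Let $\Z_\delta$ be the cable system of $\delta\Z^2$, that is, the union of its closed edges. For a closed set $S\subset\C$, let $S^\delta$ consist of the vertices $x$ such that $x+[-\frac\delta2,\frac\delta2]^2$ meets $S$, together with the edges between them. If $S$ is connected, so is $S^\delta$. Put $D_\delta=\Z_\delta\setminus(\C\setminus D)^\delta$. We consider two lattice models $\cL_\delta$ of intensity $\theta$.

In the \emph{cable model}, $\cL_\delta$ is the soup of Brownian loops on $D_\delta$. In the \emph{random-walk model}, it is the soup of continuous-time random-walk loops in $D_\delta$, one-point loops included, and a loop is identified with the union of its vertices and edges. The second model is the trace of the first on the vertices. They have the same occupation field $(\ell_x)$, which we normalize by $\E\ell_x=\theta G_{D_\delta}(x,x)$, where $G$ is the Green function for unit conductances. Their clusters differ.

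Give the clusters of $\cL_\delta$ independent uniform signs, and let $\sigma_x$ be the sign of the cluster of the vertex $x$. For $a\in[0,1]$, define
\begin{equation}\label{eq:field}
 w_x=\frac{|\log\delta|^{1-\theta-a}}{\Gamma(1+a)}(2\pi\ell_x)^a,
 \qquad
 h^\delta_a(f)=\delta^2\sum_{x\in D_\delta\cap\delta\Z^2}\sigma_xw_xf(x).
\end{equation}
The choice $a=1-\theta$ gives the field in the conjecture, and $a=0$ gives the field of signs.

\begin{theorem}[The scaling limit]\label{thm:main}
Let $0<\theta\le\frac12$ and $s>1$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Almost surely, for every cluster $\cC$ of $\cL$ there is a Radon measure $\nu_\cC$ on $D$ such that
\begin{equation}\label{eq:mink}
 \nu_\cC(f)=\lim_{r\downarrow0}|\log r|^{1-\theta}\int_Df(z)\one_{\{\dist(z,\cC)<r\}}\,dz,
 \qquad f\in C_c(D).
\end{equation}
With independent uniform signs $\sigma_\cC$, the series $h_\theta=\sum_\cC\sigma_\cC\nu_\cC$ converges in probability in $H^{-s}_{\rm loc}(D)$, and its sum is not almost surely zero.
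\item In both lattice models and for every $a\in[0,1]$,
\[
 (\cL_\delta,h_a^\delta)\Longrightarrow(\cL,h_\theta)\qquad(\delta\downarrow0).
\]
The soups converge in the sense of their macroscopic loops, and the fields converge in $H^{-s}_{\rm loc}(D)$.
\end{enumerate}
\end{theorem}

In~\cite{JLQb}, the factor $|\log r|^{1-\theta}$ in~\eqref{eq:mink} is replaced by the reciprocal of a one-arm probability. By Theorem~\ref{thm:arm} below, the field constructed there is a deterministic multiple of our $h_\theta$. Our proofs do not use the results of~\cite{JLQa,JLQb}.

For $\theta=a=\frac12$ in the cable model, $h^\delta_a$ is twice the discrete GFF. In that case the theorem agrees with the known results of~\cite{ALS20a,ALS23}, including the constant in front of the Minkowski content.

\subsection{The one-point density}

A \emph{continuum} is a compact connected set with more than one point. For a closed set $A$, let $K(A)$ be the closure of the union of $A$ and all clusters of $\cL$ that meet $A$. Define $K_\delta(A)$ in the same way from $\cL_\delta$. Let $z^\delta$ denote a vertex nearest to $z$.

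\begin{theorem}[One-point density]\label{thm:arm}
Let $A\subset D$ be a continuum and let $z\in D\setminus A$. There is a constant $u_A(z)\in(0,\infty)$ such that
\[
 \lim_{r\downarrow0}|\log r|^{1-\theta}\,\P[\dist(z,K(A))<r]=u_A(z).
\]
Moreover, in both lattice models,
\[
 \lim_{\delta\downarrow0}|\log\delta|^{1-\theta}\,\P[z^\delta\in K_\delta(A^\delta)]=u_A(z).
\]
\end{theorem}

When $A$ is a circle around $z$, this sharpens the crossing estimate of~\cite{JLQa}. For Brownian loop-catchers, which have central charge $-2<c<0$, the corresponding continuum statement is~\cite[Theorem~1.2]{Cai26}.

\subsection{Convergence of clusters}

Couple $\cL_\delta$ with $\cL$ so that the macroscopic loops converge; see (F2) in Section~\ref{sec:setup}.

\begin{theorem}[Convergence of clusters]\label{thm:clusters}
For every continuum $A\subset D$, and in both lattice models, $K_\delta(A^\delta)\to K(A)$ in probability for the Hausdorff distance.
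\end{theorem}

For the outer boundaries of outermost clusters, convergence is due to Lupu~\cite{Lup19}, following van de Brug, Camia and Lis~\cite{BCL16}. Aru, Lupu and Sep\'ulveda~\cite{ALS20b} treated whole clusters in the critical cable model. We need whole clusters, with their holes, for all $\theta\le\frac12$. The test gives a short proof that does not use SLE.

\subsection{Proof strategies}

Let $m(K,E)$ be the mass of the loops that meet both $K$ and $E$. The method of~\cite{Cai26} starts from the symmetric kernel $\one_{\{K\cap E=\varnothing\}}e^{-\lambda m(K,E)}$, with $0<\lambda\le1$. One replaces $E$ by a random probe and exchanges the two expectations. This computes moments of Green functions in the complement of $K$, and several probes sharing one loop soup give mixed moments. Probes at all scales, followed by a Tauberian theorem, give the one-point density. The method was applied to three-dimensional loop-erased walk in~\cite{CLS26}, and it has a precursor for hulls of positive central charge in~\cite{CG25}. We use it with $\lambda=-\theta$, and our probes are clusters of balls. There are three stages.

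\medskip
\noindent\emph{One probe: the limit of a cluster.}
A subsequential limit of lattice clusters contains the Brownian cluster. Testing it against an independent Brownian cluster shows that it cannot be larger. The only input from the GFF is that lattice clusters stay away from the boundary of their domain.

\medskip
\noindent\emph{Two probes: transport across scales.}
Let $T_x=\log(1/\dist(x,K))$. A probe of radius $e^{-L}$ at $x$ measures the quantity $(L-T_x)^{-\theta}$, which is essentially a power of the Green function of $D\setminus K$ at that scale. Two probes have covariance of order $L^{-2}$. It follows that spatial averages of
\begin{equation}\label{eq:M}
 M_L(x)=L^{1-\theta}-(L-T_x)_+^{1-\theta}
\end{equation}
vary by at most $O(L^{-\theta})$ beyond level $L$, uniformly in the mesh. This is the main new estimate. It requires no two-point estimate for the cluster itself.

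\medskip
\noindent\emph{The last scale: local times.}
At $L=\log(1/\delta)$ we use the local time at a vertex as the probe. This identifies $M_L$ with a multiple of $\ell^{1-\theta}\one_K$. At $\theta=\frac12$, conditional expectations given a cluster were used in a similar way in~\cite{ALS20a,Lup25}. Inverting an Abel transform then turns $M_L$ into the Minkowski content.

\subsection{Outlook}

\begin{enumerate}[label=\textbf{\arabic*.},leftmargin=*]
\item \textbf{Exact formulas.} We obtain $u_A(z)$ as a limit. It would be interesting to express it through the SLE loop measure, and to compute the covariance of $h_\theta$.
\item \textbf{The boundary.} Our convergence is local. We do not address test functions that are supported up to $\partial D$.
\end{enumerate}

\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:prelim} collects the properties of loop soups that we use. Section~\ref{sec:clusters} proves Theorem~\ref{thm:clusters}. Section~\ref{sec:test} develops the test across scales. Section~\ref{sec:arm} proves Theorem~\ref{thm:arm}, and Section~\ref{sec:field} proves Theorem~\ref{thm:main}.

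\section{Loop soups and their clusters}\label{sec:prelim}

\subsection{Discrete setup}\label{sec:setup}

After rescaling, we assume that $\diam D\le1/e$. Put
\[
 \Lambda=\log\frac1\delta,\qquad t_{xy}=\log\frac1{|x-y|\vee\delta},\qquad g=2\pi G_{D_\delta}.
\]
We write $m$ and $m_\delta$ for the loop masses in $D$ and $D_\delta$, at intensity one. The clusters $K^E(A)$ and $K_\delta^E(A)$ are formed using only the loops that avoid $E$. Unless stated otherwise, each argument applies to both lattice models. We use the following standard facts.

\begin{enumerate}[label=\textup{(F\arabic*)},leftmargin=3em]
\item For the soup in a subdomain $U\subset D_\delta$ and $s_x\ge0$,
$\E e^{-\sum s_x\ell_x}=\det(I+G_U\operatorname{diag}(s))^{-\theta}$. For disjoint vertex sets $B$ and $K$,
\[
 m_\delta(B,K)=\log\det\bigl(G_{D_\delta}|_B\bigr)-\log\det\bigl(G_{D_\delta\setminus K}|_B\bigr).
\]
See~\cite{LJ11,Lup16}.

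\item For $\varepsilon>0$, the lattice loop measure restricted to loops of diameter greater than $\varepsilon$ converges weakly to its Brownian counterpart, which is finite. Loops are compared in the uniform distance modulo reparametrization. See~\cite{LT07} and the tail bounds in~\cite[Section~3.3]{Cai26}. We couple the soups so that, for each $\varepsilon$ and with probability tending to one, these loops are matched in pairs at distance $o(1)$. We call matched loops \emph{partners}.

\item Let $\cF$ be the $\sigma$-field generated by the loops that make up $K=K_\delta(A)$. Given $\cF$, the other loops form a soup in $D_\delta\setminus K$. This follows by revealing the loops that meet $A$, then the loops that meet those, and so on.

\item Uniformly for $x$ in a compact subset of $D$, we have $g(z,x)=t_{zx}+O(1)$ on $D_\delta$ and its boundary. We also use the Harnack inequality, the gradient estimate for positive harmonic functions, and the Beurling estimate; see~\cite[Chapter~6]{LL10}.
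\end{enumerate}

The next lemma says that intersections with Brownian loops are stable.

\begin{lemma}\label{lem:stable}
Let $S\subset\C$ be connected, with more than one point. Almost every Brownian loop $\omega$ that meets $\overline S$ has the following property. If $\omega_n\to\omega$, and if $S_n$ are connected sets with $\dist(z,S_n)\to0$ for all $z\in S$, then $\omega_n$ meets $S_n$ for all large $n$. In particular, $\omega$ meets $S$.
\end{lemma}

\begin{proof}
Let $z$ be the first point of $\overline S$ visited by $\omega$. By scaling and Blumenthal's law, there are arbitrarily small $s$ for which a Brownian motion from $z$ crosses each of the four rectangles $z+i^k([-3s,3s]\times[s,2s])$ lengthwise. The strong Markov property and the local absolute continuity of the bridge give the same for $\omega$. Every path close enough to $\omega$ then contains a circuit that separates a neighborhood of $z$ from the exterior of $z+[-3s,3s]^2$. If $s$ is small and $n$ is large, $S_n$ has points on both sides of this circuit.
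\end{proof}

Together with the Mecke formula, this has two consequences. First, the partners of any finite chain of loops starting from a continuum $A$ form a chain starting from $A^\delta$, with probability tending to one. Second, almost surely no loop of $\cL$ meets the closure of a cluster other than its own. The last assertion of the lemma also holds for cable loops, since cable Brownian motion immediately enters every direction from its starting point.

\subsection{The restriction identity}

For closed sets $K$ and $E$, put
\[
 \Psi(K,E)=\one_{\{K\cap E=\varnothing\}}e^{\theta m(K,E)},
\]
and define $\Psi_\delta$ using $m_\delta$. The following is the usual restriction property of the loop soup~\cite{LW04,SW12}, in the form needed for the test.

\begin{lemma}\label{lem:restriction}
Let $A\subset D$ be a continuum and let $E$ be a closed set disjoint from $A$. For measurable $\phi\ge0$,
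\begin{equation}\label{eq:restriction}
 \E\bigl[\phi(K(A))\Psi(K(A),E)\bigr]=\E\bigl[\phi(K^E(A))\one_{\{K^E(A)\cap E=\varnothing\}}\bigr].
\end{equation}
The same identity holds on the lattice, for a connected subgraph $A$.
\end{lemma}

\begin{proof}
The loops that meet $E$ are independent of $K^E(A)$. Up to a null event, $K(A)$ avoids $E$ exactly when $K^E(A)$ avoids $E$ and none of these loops meets $K^E(A)$. Here we use Lemma~\ref{lem:stable} to pass between a cluster and its closure. On this event $K(A)=K^E(A)$. Given $K^E(A)$, the probability that none of these loops meets it is $e^{-\theta m(K^E(A),E)}$.
\end{proof}

\subsection{Clusters stay away from the boundary}

We now use the assumption $\theta\le\frac12$. The Green function computation below is a one-sided version of an identity of Lupu and Werner~\cite{LW18}.

\begin{lemma}\label{lem:boundary}
For all $\rho,p>0$ there are $\eta,\delta_0>0$ with the following property. Let $\delta\le\delta_0$. Let $E$ be a subgraph of $\Z_\delta$ whose complement $U$ is bounded and whose components all have diameter at least $\rho$. Let $A$ be a subgraph with $\diam A\le1/\rho$ and $\dist(A,E)\ge\rho$. Then, for a loop soup in $U$, the closed cluster $J$ of $A$ satisfies $\P[\dist(J,E)\le\eta]\le p$.
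\end{lemma}

\begin{proof}
By monotonicity it suffices to treat the cable model with $\theta=\frac12$. Let $\capa(J)$ be the effective conductance between $J$ and $E$. Suppose that $\dist(J,E)\le\eta$, where $\delta\le\eta<\rho/20$, and choose a vertex $z\in E$ within $2\eta$ of $J$. If $3\eta\le k\delta\le\rho/4$, the boundary of the square $z+[-k\delta,k\delta]^2$ is a cycle of $8k$ edges that meets both $J$ and $E$. A function equal to $1$ on $J$ and $0$ on $E$ has energy at least $1/(8k)$ on this cycle. Hence
\begin{equation}\label{eq:cap}
 \capa(J)\ge\tfrac18\log(\rho/\eta)-C\qquad\text{on }\{\dist(J,E)\le\eta\}.
\end{equation}

Let $\psi$ be the cable GFF in $U$ with boundary value $u>0$, and let $H$ be the closure of the part of $\{\psi>0\}$ connected to $E$. By the isomorphism theorem in~\cite[Section~2]{ALS20b}, $H$ has the law of the closed cluster of $E$ after adding to the soup an independent Poisson process of excursions from $E$, of intensity $u^2/2$. The mass of the excursions that meet $J$ is $u^2\capa(J)/2$. Therefore
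\begin{equation}\label{eq:exc}
 \E\bigl[1-e^{-u^2\capa(J)/2}\bigr]\le\P[H\cap A\ne\varnothing].
\end{equation}
We have $\psi\ge0$ on $H$. Given $H$ and $\psi|_H$, the field outside $H$ is a GFF with zero boundary values~\cite{Lup16}. Thus, for each vertex $x$,
\[
 e^{-u+G_U(x,x)/2}=\E e^{-\psi_x}\le\E e^{G_{U\setminus H}(x,x)/2}.
\]
Writing $\Delta_x=G_U(x,x)-G_{U\setminus H}(x,x)$, we obtain $\E[1-e^{-\Delta_x/2}]\le u$.

Choose a $\rho/10$-net of vertices of $A$, of size bounded in terms of $\rho$. If $H$ meets $A$, then $H$ crosses the annulus $B(x,\rho/4)\setminus B(x,\rho/8)$ for some $x$ in the net. With probability at least $c$, the walk from $x$ makes a circuit in this annulus before leaving $B(x,\rho/4)$, and so hits $H$. Since $G_U(\cdot,x)\ge c$ on $B(x,\rho/4)$, this gives $\Delta_x\ge c^2$. The right side of~\eqref{eq:exc} is therefore at most $C_\rho u$. Take $u=(\log(\rho/\eta))^{-1/2}$ and use~\eqref{eq:cap}.
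\end{proof}

\begin{corollary}\label{cor:boundary}
The following statements hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $A\subset D$ be a continuum, and let $E$ be empty or a continuum disjoint from $A$. Almost surely, $K^E(A)$ is disjoint from $E\cup\partial D$.
\item Let $D_0\subset D$ be compact and let $\eta>0$. With probability tending to one as $\delta\downarrow0$ and then $\varepsilon\downarrow0$, every cluster of $\cL_\delta$ that meets $D_0$ and has diameter at least $\eta$ contains a loop of diameter greater than $\varepsilon$. Almost surely, only finitely many clusters of $\cL$ meet $D_0$ and have diameter at least $\eta$.
\end{enumerate}
\end{corollary}

\begin{proof}
The partners of a finite chain that avoids $E$ eventually form a chain that avoids $E^\delta$. Thus (i) follows from Lemma~\ref{lem:boundary}, applied to $(E\cup(\C\setminus D))^\delta$.

For (ii), cover $D_0$ by finitely many balls $B(z,\rho)$ with $B(z,3\rho)\subset D$ and $5\rho<\eta$. A cluster as in the statement contains a chain that starts in one of these balls and leaves $B(z,2\rho)$. If all its loops have diameter at most $\varepsilon$, an initial part of the chain stays in $B(z,2\rho)$ and comes within $\varepsilon+2\delta$ of its boundary. Lemma~\ref{lem:boundary} shows that this is unlikely. In the continuum, part (i) for the domain $B(z,2\rho)$ shows that it is impossible for some random $\varepsilon>0$. Only finitely many loops have diameter greater than $\varepsilon$.
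\end{proof}

\section{The test with one probe: proof of Theorem~\ref{thm:clusters}}\label{sec:clusters}

Fix a continuum $A\subset D$, and write $K=K(A)$ and $K_\delta=K_\delta(A^\delta)$. Let $(K,K')$ be a subsequential limit in law of $(K,K_\delta)$. Convergence of finite chains gives $K\subset K'$, and Lemma~\ref{lem:boundary} gives $K'\subset D$. We must show that $K'=K$.

\begin{lemma}\label{lem:limit}
For every continuum $E\subset D$ disjoint from $A$, we have $\E\Psi(K',E)\ge1$.
\end{lemma}

\begin{proof}
Fix $p>0$. By Lemmas~\ref{lem:restriction} and~\ref{lem:boundary}, there is $\eta>0$ such that, for small $\delta$,
\[
 \E\bigl[\one_{\{\dist(K_\delta,E)\ge\eta\}}e^{\theta m_\delta(K_\delta,E^\delta)}\bigr]
 =\P\bigl[\dist(K_\delta^{E^\delta}(A^\delta),E)\ge\eta\bigr]\ge1-p.
\]
By (F2), the integrand on the left is bounded uniformly in $\delta$. Pass to a Skorokhod representation. On the event $\dist(K',E)\ge\eta$, apply (F2) to small closed neighborhoods of $K'$ and $E$, and then shrink these neighborhoods. This gives $\limsup m_\delta(K_\delta,E^\delta)\le m(K',E)$. The reverse Fatou lemma yields $\E\Psi(K',E)\ge1-p$.
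\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clusters}]
Let $F\subset D\setminus A$ be a closed ball. As a probe, take the closed cluster $J$ of $F$ in a Brownian loop soup independent of $K'$. It is a continuum in $D$ by Corollary~\ref{cor:boundary}(i). For fixed $K'$, Lemma~\ref{lem:restriction} bounds the expectation of $\Psi(J,K')$ by $\one_{\{K'\cap F=\varnothing\}}$. For fixed $J$, we can apply Lemma~\ref{lem:limit}. Since $\Psi$ is symmetric, Fubini's theorem gives
\begin{equation}\label{eq:fubini}
 \P[K'\cap F=\varnothing]\ge\E\Psi(K',J)\ge\P[K(F)\cap A=\varnothing].
\end{equation}
If $K\cap F=\varnothing$, then no chain joins $F$ to $A$. In that case $K(F)=K^A(F)$, and this set almost surely avoids $A$ by Corollary~\ref{cor:boundary}(i). So the right side of~\eqref{eq:fubini} is at least $\P[K\cap F=\varnothing]$. Since $K\subset K'$, the two sets almost surely avoid the same balls $F$ with rational center and radius. Hence $K'=K$.
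\end{proof}

\section{The Green function test across scales}\label{sec:test}

This section takes place on the lattice. Fix a compact set $D_0\subset D$ and $\rho>0$. Call a nonempty closed set $K\subset\Z_\delta$ \emph{thick} if every component of $K\cup(\Z_\delta\setminus D_\delta)$ has diameter at least $\rho$. If $A$ is thick, so is $K_\delta(A)$. All our sets $K$ are within distance one of every point of $D$, and we put
\[
 T_x=\log\frac1{\dist(x,K)}\in[0,\infty].
\]
Throughout, $x$ and $y$ are vertices in $D_0$, and $\delta$ is small. Constants may depend on $\theta,a,D,D_0$ and $\rho$, but not on $K$, $x$, $y$, $\delta$ or the scale $L$. For $f$ supported in $D_0$, write
\[
 \langle F,f\rangle=\delta^2\sum_xF(x)f(x),\qquad
 \cN(f)^2=\delta^4\sum_{x,y}|f(x)f(y)|\,t_{xy}^3.
\]
Note that $\cN(f)\le C\|f\|_\infty$.

\subsection{Green functions and loop masses}

\begin{lemma}\label{lem:mass}
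There are constants $C_0$ and $L_0$ such that the following hold for thick $K$, for $L_0\le L\le\Lambda$, and for $r=e^{-L}$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $2\pi G_{D_\delta\setminus K}(x,x)=(\Lambda-T_x)_++O(1)$.
\item If $T_x\le L-C_0$, and if $S\subset B(x,2r)$ contains all vertices within distance $r$ of $x$, then
\[
 m_\delta(S,K)=\log\frac L{L-T_x}+O\Bigl(\frac1{L-T_x}\Bigr).
\]
\item If $t_{xy}\le L/2$, then $m_\delta(B(x,2r),B(y,2r))\le Ct_{xy}^2/L^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The estimates are unchanged if $L$ or $T_x\wedge\Lambda$ is modified by $O(1)$. By monotonicity, we may therefore replace each set by the vertices that it contains, or by the vertices within distance $\delta$ of it. So let $K$ be a vertex set, and let $B$ be the set of vertices in a ball around $x$ of radius between $r$ and $3r$.

Let $X$ be a simple random walk, and let $\tau$ be the first time at which it hits $K$ or leaves $D_\delta$. Suppose first that $K$ is thick and that $u$ is a vertex with $|u-x|\le e^{-T_x}/2$. By the Beurling estimate, $\log(|X_\tau-x|\vee\delta)$ exceeds $-(T_x\wedge\Lambda)$ by a variable of bounded expectation. Thus (F4) gives
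\begin{equation}\label{eq:beurling}
 \E_u\,g(X_\tau,x)=T_x\wedge\Lambda+O(1).
\end{equation}
Taking $u=x$ proves (i).

Now let $K$ be any vertex set at distance $d\ge e^{C_0}r$ from $x$. For $u,v\in B$, let $\Pi(u,v)$ be the probability that the walk from $u$ hits $K$ and afterwards first enters $B$ at $v$, all before leaving $D_\delta$. The Markov property gives $G_{D_\delta\setminus K}|_B=(I-\Pi)G_{D_\delta}|_B$. By (F1),
\[
 m_\delta(B,K)=-\log\det(I-\Pi)=\sum_{n\ge1}\frac1n\tr\Pi^n.
\]
Each function $\Pi(\cdot,v)$ extends to a nonnegative harmonic function on $D_\delta\setminus K$. Hence $\Pi(u,v)\le(1+Cr/d)\Pi(u',v)$ for $u,u'\in B$.

Assume $\Pi\ne0$, and let $\lambda$ and $\varphi$ be its Perron eigenvalue and eigenvector. The stochastic matrix $P(u,v)=\Pi(u,v)\varphi(v)/(\lambda\varphi(u))$ satisfies $P(u,v)\le(1+\varepsilon)P(u',v)$, where $\varepsilon=C'r/d\le\frac12$ if $C_0$ is large. It therefore contracts oscillations by a factor $\varepsilon$, and
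\[
 |\tr P^n-1|\le\sum_v\operatorname{osc}P^n(\cdot,v)\le\varepsilon^n.
\]
Since $\tr\Pi^n=\lambda^n\tr P^n$, we obtain
\begin{equation}\label{eq:perron}
 |m_\delta(B,K)+\log(1-\lambda)|\le2\varepsilon\lambda.
\end{equation}

The eigenvalue $\lambda$ lies between the smallest and largest row sums of $\Pi$. By optional stopping and (F4), a walk from $z\notin B$ hits $B$ before leaving $D_\delta$ with probability $g(z,x)/(L+O(1))$. Thus
\begin{equation}\label{eq:rows}
 \sum_v\Pi(u,v)=\frac{\E_u\,g(X_\tau,x)}{L+O(1)}.
\end{equation}
For thick $K$, \eqref{eq:beurling} now gives $1-\lambda=(L-T_x+O(1))/(L+O(1))$, and (ii) follows from~\eqref{eq:perron}.

If $K$ is a ball around $y$ as in (iii), the walk from $u$ hits it with probability at most $(t_{xy}+C)/(L-C)$, and $g(\cdot,x)\le t_{xy}+C$ on it. Hence $\lambda\le((t_{xy}+C)/(L-C))^2\le\frac12$ for large $L_0$. This proves (iii).
\end{proof}

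\subsection{Probes at intermediate scales}

Let $r=e^{-L}$, and let $J$ be the closed cluster of $\overline{B(x,r)}^{\,\delta}$ in $\cL_\delta$. Define
\[
 \mathsf E_L(x)=\{J\subset B(x,2r)\},\qquad
 Y_L(x)=\frac{\one_{\mathsf E_L(x)}}{\P[\mathsf E_L(x)]}.
\]
Our probe is $J$ conditioned on $\mathsf E_L(x)$. The event $\mathsf E_L(x)$ depends only on the loops that meet $B(x,2r)$. Let $K$ be a closed set that avoids $B(x,2r)$. By Lemma~\ref{lem:restriction}, the probability of $\mathsf E_L(x)$ for a soup in $D_\delta\setminus K$ satisfies
\begin{equation}\label{eq:probe}
 \frac{\P_{D_\delta\setminus K}[\mathsf E_L(x)]}{\P[\mathsf E_L(x)]}
 =\E\bigl[\Psi_\delta(J,K)\mid\mathsf E_L(x)\bigr].
\end{equation}

\begin{lemma}[Two probes]\label{lem:two}
After increasing $L_0$, there is $C_1$ such that, for $L_0\le L\le\Lambda-C_1$,
\[
 Y_L(x)\le CL^\theta,\qquad |\Cov(Y_L(x),Y_L(y))|\le Ct_{xy}^3/L^2.
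\]
In particular, $\|\langle Y_L-1,f\rangle\|_2\le C\cN(f)/L$.
\end{lemma}

\begin{proof}
Let $E=(\C\setminus B(x,2r))^\delta$. Apply Lemma~\ref{lem:boundary} after rescaling by $r$. If $C_1$ is large, there is a constant $\eta>0$ such that the cluster formed from the loops avoiding $E$ lies in $B(x,(2-\eta)r)$ with probability at least $\frac12$. Therefore
\[
 \P[\mathsf E_L(x)]\ge\tfrac12\exp\{-\theta m_\delta(B(x,(2-\eta)r),E)\}.
\]
The loops counted here that stay within distance $e^{C_0+1}r$ of $x$ have bounded mass, by (F2) and scaling. The others have mass at most $\log L+C$, by Lemma~\ref{lem:mass}(ii). This proves the first bound.

If $t_{xy}>L/2$, the first bound gives $|\Cov(Y_L(x),Y_L(y))|\le CL^\theta\le Ct_{xy}^3/L^2$. If $t_{xy}\le L/2$, reveal the cluster at $x$ and use (F3) and~\eqref{eq:probe}. We obtain
\[
 \E[Y_L(x)Y_L(y)]=\E\,e^{\theta m_\delta(J_x,J_y)},
\]
where $J_x$ and $J_y$ are independent probes at $x$ and $y$. By Lemma~\ref{lem:mass}(iii), this lies between $1$ and $1+Ct_{xy}^2/L^2$.
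\end{proof}

From now on, let $A$ be a thick connected subgraph, let $K=K_\delta(A)$, and let $\cF$ be as in (F3). Recall $M_L(x)$ from~\eqref{eq:M}, and put
\[
 W_L(x)=(1+(L-T_x)_+)^{-\theta}\le1.
\]

\begin{proposition}[Transport across scales]\label{prop:transport}
For $L_0\le L\le L'\le\Lambda$ there are centered random variables $Z(x)$ with
\begin{equation}\label{eq:Zbound}
 \|\langle Z,f\rangle\|_2\le C\cN(f)L^{-\theta},
\end{equation}
such that, almost surely, for every $x$ with $\dist(x,A)>2e^{-L}$,
\begin{equation}\label{eq:transport}
 \bigl|M_{L'}(x)-M_L(x)-\E[Z(x)\mid\cF]\bigr|\le CW_L(x).
\end{equation}
\end{proposition}

\begin{proof}
Changing $L'$ by at most $C_1$, while keeping it at least $L$, changes $M_{L'}(x)$ by $O(W_L(x))$. So we may assume that $L'\le\Lambda-C_1$; if $L>\Lambda-C_1$, we take $Z=0$. Fix $s\in[L,L']$, and write $T=T_x$. There are three cases.

If $T\le s-C_0$, then (F3), \eqref{eq:probe} and Lemma~\ref{lem:mass}(ii) give
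\[
 s^{-\theta}\E[Y_s(x)\mid\cF]=(s-T)^{-\theta}+O\bigl((s-T)^{-1-\theta}\bigr).
\]
If $T\ge s+1$, a chain joins the ball of radius $e^{-s}$ around $x$ to $A$. Then $\mathsf E_s(x)$ fails, and the left side is zero. In the remaining case, the left side is bounded, by Lemma~\ref{lem:two}. Altogether,
\[
 \bigl|s^{-\theta}\E[Y_s(x)\mid\cF]-(s-T)^{-\theta}\one_{\{s>T\}}\bigr|\le C\beta(s-T),
\]
where $\beta(u)=0$ for $u\le-1$, $\beta(u)=|u|^{-\theta}$ for $|u|<1$, and $\beta(u)=u^{-1-\theta}$ for $u\ge1$. Note that $\int_L^\infty\beta(s-T)\,ds\le CW_L(x)$. Since
\[
 M_{L'}(x)-M_L(x)=(1-\theta)\int_L^{L'}\bigl(s^{-\theta}-(s-T)^{-\theta}\one_{\{s>T\}}\bigr)\,ds,
\]
we obtain~\eqref{eq:transport} with
\[
 Z(x)=(1-\theta)\int_L^{L'}s^{-\theta}(1-Y_s(x))\,ds.
\]
By Lemma~\ref{lem:two} and Minkowski's inequality, $\|\langle Z,f\rangle\|_2\le C\cN(f)\int_L^\infty s^{-1-\theta}\,ds$.
\end{proof}

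\subsection{The probe at a vertex}

\begin{lemma}\label{lem:vertex}
For $0<a\le1$ there are centered random variables $Z_a(x)$ with $\|\langle Z_a,f\rangle\|_2\le C\cN(f)\Lambda^{a-1}$, such that
\begin{equation}\label{eq:vertex}
 \frac{\Gamma(\theta)}{\Gamma(\theta+a)}(2\pi\ell_x)^a\one_{\{x\in K\}}
 =\Lambda^a-(\Lambda-T_x)_+^a+\E[Z_a(x)\mid\cF]+O\bigl((1+(\Lambda-T_x)_+)^{a-1}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
By (F1), $\xi_x=\ell_x/G_{D_\delta}(x,x)$ has the Gamma$(\theta)$ law. Hence
\[
 Z_a(x)=\frac{\Gamma(\theta)}{\Gamma(\theta+a)}(2\pi\ell_x)^a-g(x,x)^a
\]
is centered. On $\{x\in K\}$, the local time $\ell_x$ is determined by $\cF$. On $\{x\notin K\}$, it is conditionally $G_{D_\delta\setminus K}(x,x)$ times a Gamma$(\theta)$ variable. So the left side of~\eqref{eq:vertex} equals
\[
 \E[Z_a(x)\mid\cF]+g(x,x)^a-(2\pi G_{D_\delta\setminus K}(x,x))^a,
\]
and Lemma~\ref{lem:mass}(i) gives~\eqref{eq:vertex}.

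Let $q=g(x,y)^2/(g(x,x)g(y,y))$, so that $q\le Ct_{xy}^2/\Lambda^2$. By (F1) and the binomial series,
\[
 \Cov(e^{-u\xi_x},e^{-v\xi_y})
 =\sum_{n\ge1}\frac{\Gamma(\theta+n)}{\Gamma(\theta)\,n!}\,q^n\,\frac{u^n}{(1+u)^{n+\theta}}\,\frac{v^n}{(1+v)^{n+\theta}}.
\]
For $a<1$, the power $\xi^a$ is a positive mixture of the functions $1-e^{-u\xi}$. Thus $\Cov(\xi_x^a,\xi_y^a)=\sum_{n\ge1}c_n^2q^n$, with coefficients independent of $x$ and $y$. Taking $x=y$ shows that $\sum c_n^2<\infty$, so the covariance lies in $[0,Cq]$. For $a=1$ it equals $\theta q$. This proves the $L^2$ bound.
\end{proof}

\section{The one-point density and the Minkowski content}\label{sec:arm}

Fix a continuum $A\subset D$, and write $K=K(A)$ and $K_\delta=K_\delta(A^\delta)$. We write $T^\delta,M^\delta,W^\delta$ for the quantities associated with $K_\delta$. We write $T$ and $M$ for those defined by the same formulas from $K$, at all points of $D$. Recall the weights $w_x$ from~\eqref{eq:field}, and put $\nu_S^\delta(f)=\langle w\one_S,f\rangle$.

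\begin{proposition}\label{prop:content}
There is a random Radon measure $\nu_A$ on $D\setminus A$ such that, almost surely, for all $f\in C_c(D\setminus A)$,
\[
 t^{1-\theta}\int f(z)\one_{\{T_z>t\}}\,dz\longrightarrow\nu_A(f)\qquad(t\to\infty).
\]
For each such $f$, this convergence also holds in $L^1$. Moreover, $\nu^\delta_{K_\delta}(f)\to\nu_A(f)$ in $L^1$ for every $a\in[0,1]$.
\end{proposition}

We prove this together with Theorem~\ref{thm:arm}. Fix $f\in C_c(D\setminus A)$ with $f\ge0$. Below, $x$ ranges over the vertices of a fixed compact subset of $D\setminus A$. Constants may depend on this set, on $A$ and on $f$.

\subsection{A Cauchy estimate}

Take expectations in~\eqref{eq:transport}, with $L$ a large constant. This shows that $\E M^\delta_{L'}(x)\le C$ for all $L'\le\Lambda$. Since $M_L^\delta(x)=L^{1-\theta}$ when $T_x^\delta\ge L$, it follows that
\begin{equation}\label{eq:tail}
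 \P[T_x^\delta\ge L]\le CL^{\theta-1},\qquad
 \E W_L^\delta(x)\le CL^{-\theta}+\P[T^\delta_x\ge L/2]\le CL^{-\theta}
\end{equation}
for $0<L\le\Lambda$. Using Proposition~\ref{prop:transport} again, we find that, for $0<L\le L'\le\Lambda$,
\begin{equation}\label{eq:cauchy}
 \|\langle M^\delta_{L'}-M^\delta_L,f\rangle\|_1\le CL^{-\theta},
 \qquad
 |\E M^\delta_{L'}(x)-\E M^\delta_L(x)|\le CL^{-\theta}.
\end{equation}
For bounded $L$, these estimates follow from the bound on the mean.

For fixed $L$, the quantity $M_L(z)$ is a bounded, uniformly continuous function of $\dist(z,K)$. By Theorem~\ref{thm:clusters}, $\langle M_L^\delta,f\rangle\to\int M_Lf$ in $L^1$, and $\E M_L^\delta(z^\delta)\to\E M_L(z)$. So~\eqref{eq:cauchy} passes to the continuum, where the families are Cauchy as $L\to\infty$. Put
\[
 b=\frac{\sin(\pi\theta)}{\pi(1-\theta)},
\]
and denote the limits by $\nu_A(f)/b$ and $u_A(z)/b$. Then
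\begin{equation}\label{eq:rate}
 \Bigl\|b\int M_Lf-\nu_A(f)\Bigr\|_1\le CL^{-\theta},
 \qquad |b\,\E M_L(z)-u_A(z)|\le CL^{-\theta}.
\end{equation}
Together, \eqref{eq:cauchy} and~\eqref{eq:rate} give
\begin{equation}\label{eq:latticerate}
 \|b\langle M^\delta_L,f\rangle-\nu_A(f)\|_1\le CL^{-\theta}+o(1)
\end{equation}
as $\delta\downarrow0$, uniformly in $0<L\le\Lambda$. The same holds for $|b\,\E M_L^\delta(z^\delta)-u_A(z)|$.

\subsection{Tauberian inversion}

We have $M_L(z)=(1-\theta)\int_0^L(L-s)^{-\theta}\one_{\{T_z>s\}}\,ds$. Since
\[
 \int_s^t(t-L)^{\theta-1}(L-s)^{-\theta}\,dL=\frac\pi{\sin(\pi\theta)},
\]
this Abel transform is inverted by
\begin{equation}\label{eq:abel}
 \int_0^t\one_{\{T_z>s\}}\,ds=b\int_0^t(t-L)^{\theta-1}M_L(z)\,dL.
\end{equation}
The same identity holds on the lattice.

\begin{proof}[Proof of Proposition~\ref{prop:content} and Theorem~\ref{thm:arm}]
\emph{The continuum.}
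Let $V(s)=\int f(z)\one_{\{T_z>s\}}\,dz$. By~\eqref{eq:rate} and~\eqref{eq:abel},
\begin{equation}\label{eq:integrated}
 \Bigl\|\int_0^tV(s)\,ds-\frac{t^\theta}\theta\nu_A(f)\Bigr\|_1\le C,
 \qquad
 \Bigl|\int_0^t\P[T_z>s]\,ds-\frac{t^\theta}\theta u_A(z)\Bigr|\le C.
\end{equation}
The Borel--Cantelli lemma gives $t^{-\theta}\int_0^tV\to\nu_A(f)/\theta$ almost surely along each geometric sequence. By monotonicity, this holds along all $t$. Since $V$ is nonincreasing, $V(t)$ lies between its averages on $[t,(1+\varepsilon)t]$ and $[(1-\varepsilon)t,t]$. Letting $t\to\infty$ and then $\varepsilon\downarrow0$ gives $t^{1-\theta}V(t)\to\nu_A(f)$, almost surely and in $L^1$. A countable dense family of functions $f$ yields the measure $\nu_A$. In the same way, $t^{1-\theta}\P[T_z>t]\to u_A(z)$.

If $u_A(z)=0$, then~\eqref{eq:integrated} gives $\E T_z<\infty$. However, the Brownian loops that meet both $A$ and $B(z,e^{-s})$ have mass at least $c/s$ for large $s$. Indeed, with $A^\delta$ as the target set, the row sums in~\eqref{eq:rows} are at least $c/s$; now use~\eqref{eq:perron} and (F2). Hence $\P[T_z>s]\ge c'/s$, a contradiction. Thus $u_A(z)>0$.

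\emph{The lattice.}
Apply the same monotonicity argument to~\eqref{eq:latticerate} and~\eqref{eq:abel}. For every $s\in(0,1)$ we get
\begin{equation}\label{eq:profile}
 \Lambda^{1-\theta}\langle\one_{\{T^\delta>s\Lambda\}},f\rangle\longrightarrow s^{\theta-1}\nu_A(f)
 \qquad\text{in }L^1.
\end{equation}
By~\eqref{eq:tail}, the left side has mean at most $Cs^{\theta-1}$.

Let $0<a\le1$. Multiply~\eqref{eq:vertex} by $\Lambda^{1-\theta-a}$ and average against $f$. The term containing $Z_a$ has $L^2$ norm $O(\Lambda^{-\theta})$. The error term has mean $O(\Lambda^{-\theta}+\Lambda^{-a})$, as one sees by splitting at $T_x^\delta=\Lambda/2$ and using~\eqref{eq:tail}. For the main term, write
\[
 \Lambda^a-(\Lambda-T_x^\delta)_+^a=\Lambda^a\int_0^1a(1-s)^{a-1}\one_{\{T^\delta_x>s\Lambda\}}\,ds.
\]
Since
\[
 \frac{\Gamma(\theta+a)}{\Gamma(\theta)}\int_0^1a(1-s)^{a-1}s^{\theta-1}\,ds=\Gamma(1+a),
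\]
dominated convergence and~\eqref{eq:profile} give $\nu^\delta_{K_\delta}(f)\to\nu_A(f)$ in $L^1$.

It remains to treat $a=0$. Let $\zeta_x=2\pi\ell_x/\Lambda$. For $\alpha,s\in(0,1)$,
\[
 (\zeta_x^\alpha-\alpha\zeta_x)\one_{\{x\in K_\delta\}}\le\one_{\{x\in K_\delta\}}\le\one_{\{T^\delta_x>s\Lambda\}}.
\]
Multiply by $\Lambda^{1-\theta}$ and average against $f$. The two outer terms converge in $L^1$ to $(\Gamma(1+\alpha)-\alpha)\nu_A(f)$ and $s^{\theta-1}\nu_A(f)$. Letting $\alpha\downarrow0$ and $s\uparrow1$ finishes the proof of the proposition.

The lattice argument also applies with the expectation at $z^\delta$ in place of $\langle\cdot,f\rangle$; the terms containing $Z_a$ then vanish. For $a=0$ this gives $\Lambda^{1-\theta}\P[z^\delta\in K_\delta]\to u_A(z)$.
\end{proof}

\section{Convergence of the field: proof of Theorem~\ref{thm:main}}\label{sec:field}

Fix $a\in[0,1]$. We first show that small clusters contribute little, and then pass from the sets $K(A)$ to individual clusters.

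\subsection{Small clusters}

\begin{lemma}\label{lem:small}
For compact $D_0\subset D$, the sum $\E\sum_\cC\nu_\cC^\delta(\one_{D_0})^2$ over the clusters of $\cL_\delta$ is bounded as $\delta\downarrow0$. Moreover,
\[
 \lim_{\eta\downarrow0}\limsup_{\delta\downarrow0}\ \E\sum_{\cC:\ \diam\cC<\eta}\nu_\cC^\delta(\one_{D_0})^2=0.
\]
\end{lemma}

\begin{proof}
We apply Section~\ref{sec:test} on a compact neighborhood of $D_0$. Let $k_0$ be a large constant and let $k_0\le k\le\Lambda-C_1-3$ be an integer. Let $Q$ be a ball of radius $e^{-k}/10$ centered in $D_0$, and let $3Q$ be the concentric ball with three times the radius. The set $A_Q=(\C\setminus3Q)^\delta$ is connected and thick, uniformly in $Q$. Put $K_Q=K_\delta(A_Q)$. For $a>0$, Lemma~\ref{lem:vertex} gives
\[
 w_x\one_{\{x\in K_Q\}}\le C(M_\Lambda(x)+1)+c_a\Lambda^{1-\theta-a}\E[Z_a(x)\mid\cF]
\]
with a constant $c_a>0$. To see this, treat separately the cases $T_x\le\Lambda/2$ and $T_x>\Lambda/2$. For $a=0$ we simply have $w_x\one_{\{x\in K_Q\}}\le M_\Lambda(x)$. Apply Proposition~\ref{prop:transport} with $L=k+3$ and $L'=\Lambda$. Since $M_L\le L$, $W_L\le1$ and $\cN(\one_Q)\le Ck^{3/2}e^{-2k}$, we obtain
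\begin{equation}\label{eq:box}
 \E\,\nu^\delta_{K_Q}(\one_Q)^2\le Ck^3e^{-4k}.
\end{equation}

Cover $D_0$ by $O(e^{2k})$ such balls, with bounded overlap. A cluster with diameter in $(e^{-k},e^{1-k}]$ meets a bounded number of them, and it is contained in $K_Q$ whenever it meets $Q$. By the Cauchy--Schwarz inequality and~\eqref{eq:box}, these clusters contribute at most $Ck^3e^{-2k}$ to the sum. The same argument with $k=k_0$ bounds the contribution of all clusters of diameter greater than $e^{-k_0}$. The remaining clusters have diameter $O(\delta)$. They contribute $O(\delta^2\Lambda^2)$, because $\E w_x^2\le C\Lambda^2$. Summing over $k$ proves both claims.
\end{proof}

\subsection{Individual clusters and the signed sum}

List the clusters $\cC_1,\cC_2,\ldots$ of $\cL$ so that their largest loops $\omega_1,\omega_2,\ldots$ have decreasing diameters. Let $\cC_j^\delta$ be the lattice cluster containing the partner of $\omega_j$.

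\begin{lemma}\label{lem:individual}
Almost surely, the limit~\eqref{eq:mink} exists for every cluster. For every $j$ and $f\in C_c(D)$, we have $\nu^\delta_{\cC_j^\delta}(f)\to\nu_{\cC_j}(f)$ in probability. For fixed $N$, the clusters $\cC_1^\delta,\ldots,\cC_N^\delta$ are distinct with probability tending to one. Finally, for compact $D_0\subset D$ and $\eta>0$, the event
\begin{equation}\label{eq:all}
 \bigl\{\text{each lattice cluster meeting $D_0$ with diameter at least $\eta$ is among }\cC_1^\delta,\ldots,\cC_N^\delta\bigr\}
\end{equation}
has probability tending to one as $\delta\downarrow0$ and then $N\to\infty$.
\end{lemma}

\begin{proof}
The last claim follows from Corollary~\ref{cor:boundary}(ii). Indeed, a loop of diameter greater than $\varepsilon$ is joined by a finite chain to one of finitely many $\omega_j$, and finite chains persist on the lattice.

For the other claims, pass to a subsequence along which the macroscopic loops converge almost surely. We may also assume that, for every closed ball $A\subset D$ with rational center and radius, $K_\delta(A^\delta)\to K(A)$ almost surely, and that the lattice measures in Proposition~\ref{prop:content} converge vaguely almost surely.

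Fix $j$, a point $z\in\omega_j$, and $\eta>0$. The point $z$ lies in the closure of no other cluster. By Corollary~\ref{cor:boundary}(ii), there is such a ball $A\subset B(z,\eta)$, with $z$ in its interior, that meets the closure of no other cluster of diameter at least $\eta$. Then
\begin{equation}\label{eq:sandwich}
 \overline{\cC_j}\subset K(A)\subset\overline{\cC_j}\cup\overline{B(z,2\eta)}.
\end{equation}
For $f$ vanishing on $B(z,4\eta)$, Proposition~\ref{prop:content} shows that the limit~\eqref{eq:mink} for $\cC_j$ exists and equals $\nu_A(f)$. Two distinct choices of $z$, a small $\eta$ and a partition of unity give~\eqref{eq:mink} for all $f\in C_c(D)$.

For small $\delta$ we have $\cC_j^\delta\subset K_\delta(A^\delta)$. Letting $\eta\downarrow0$ in~\eqref{eq:sandwich}, and using the persistence of finite chains for the reverse inclusion, we find that $\cC_j^\delta\to\overline{\cC_j}$ in the Hausdorff distance. Since $\omega_k$ avoids $\overline{\cC_j}$ for $k\ne j$, the clusters $\cC_1^\delta,\ldots,\cC_N^\delta$ are eventually distinct.

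Return to a fixed $\eta$ and $A$. A lattice cluster that meets $A^\delta$ and leaves $B(z,4\eta)$ has diameter at least $2\eta$. On the event~\eqref{eq:all}, with $D_0$ a compact neighborhood of $A$, it equals $\cC_k^\delta$ for some $k\le N$. For small $\delta$, the Hausdorff convergence and the choice of $A$ force $k=j$. Hence, with probability tending to one, $K_\delta(A^\delta)$ and $\cC_j^\delta$ have the same vertices outside $B(z,4\eta)$. Proposition~\ref{prop:content} and the same partition of unity give the convergence of the measures.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f$ be continuous and supported in a compact set $D_0\subset D$. Given the soup, the signs are independent and centered. By Lemma~\ref{lem:small},
\begin{equation}\label{eq:second}
 \E|h_a^\delta(f)|^2=\E\sum_\cC|\nu_\cC^\delta(f)|^2\le C\|f\|_\infty^2.
\end{equation}
Lemma~\ref{lem:individual} and Fatou's lemma give the same bound for $\E\sum_j|\nu_{\cC_j}(f)|^2$. Apply these bounds to a smooth cutoff multiplied by the Fourier modes of a torus containing $D$. Since $\sum_{k\in\Z^2}(1+|k|)^{-2s}<\infty$ for $s>1$, the series defining $h_\theta$ converges in mean square in $H^{-s}_{\rm loc}(D)$. By the compact embeddings between these spaces, the family $(h_a^\delta)$ is tight in each of them.

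Let $A\subset D$ be a continuum, and let $f\in C_c(D\setminus A)$ be nonnegative and nonzero. Then $\E\nu_A(f)=\int fu_A>0$ by Theorem~\ref{thm:arm} and Proposition~\ref{prop:content}. Only finitely many clusters meet both $A$ and a small neighborhood of the support of $f$, so $\nu_A(f)\le\sum_j\nu_{\cC_j}(f)$. Therefore $\E h_\theta(f)^2=\E\sum_j\nu_{\cC_j}(f)^2>0$. This completes the proof of (i).

For (ii), fix finitely many test functions. By Lemma~\ref{lem:individual}, for each $N$ the contribution of $\cC_1^\delta,\ldots,\cC_N^\delta$ to $h_a^\delta$ converges in law, jointly with the soup, to $\sum_{j\le N}\sigma_{\cC_j}\nu_{\cC_j}$. On the event~\eqref{eq:all}, the other clusters contribute to $h_a^\delta(f)$ a centered variable whose conditional variance, given the soups, is at most
\[
 \|f\|_\infty^2\sum_{\cC:\ \diam\cC<\eta}\nu_\cC^\delta(\one_{D_0})^2.
\]
Let $\delta\downarrow0$, then $N\to\infty$, and then $\eta\downarrow0$. By Lemmas~\ref{lem:small} and~\ref{lem:individual}, this remainder tends to zero in probability. Hence every subsequential limit of $(\cL_\delta,h_a^\delta)$ has the law of $(\cL,h_\theta)$.
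\end{proof}

\end{document}
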